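# Decomposing complete graphs into regular graphs of logarithmic degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for large $n$, the complete graph $K_n$ decomposes into any prescribed $n$-vertex regular graphs whose degrees sum to $n-1$ and are at most $(\log n)/2000$. This is best possible up to the constant, since the statement fails for degrees $(2+o(1))\log n$. It extends the solution of the Oberwolfach problem by Glock, Joos, Kim, Kühn and Osthus, and contains their conjecture on regular graphs of bounded degree.

## 1. Introduction

Some of the oldest problems in combinatorics ask for a partition of the edges of a complete graph into spanning subgraphs of a prescribed shape. The pieces are Hamilton cycles in Walecki's theorem and triangle factors in Kirkman's schoolgirl problem. In 1967, Ringel asked whether they can be copies of any given $2$-factor. This became known as the Oberwolfach problem.

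Glock, Joos, Kim, Kühn and Osthus [8] solved it for all large $n$. Their main theorem decomposes $K_n$ into any $n$-vertex regular graphs of bounded degree, with degrees summing to $n-1$, under two further assumptions. The graphs must be separable, meaning that deleting few vertices leaves only small components. Moreover, linearly many of them must be copies of a single $2$-factor. They conjectured that neither assumption is needed [8, Conjecture 1.4].

Once the structure of the graphs is unrestricted, one can ask how large their degrees may be.

**Problem 1.1.** Determine the largest $\Delta^*(n)$ such that $K_n$ decomposes into every list of $n$-vertex regular graphs whose degrees are at most $\Delta^*(n)$ and sum to $n-1$.

The conjecture from [8] says that $\Delta^*(n)\to\infty$. We determine the order of magnitude of $\Delta^*(n)$. All logarithms are natural.

**Theorem 1.2.** *There is an $n_0$ such that the following holds for all $n\ge n_0$. Let $F_1,\dots,F_t$ be $n$-vertex graphs, where $F_i$ is $r_i$-regular with $r_i\le(\log n)/2000$ and $\sum_i r_i=n-1$. Then $K_n$ decomposes into $F_1,\dots,F_t$.*

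**Proposition 1.3.** *For every $\gamma>0$ and all large $n$, the conclusion of Theorem 1.2 can fail if degrees up to $(2+\gamma)\log n$ are allowed.*

Thus $\Delta^*(n)=\Theta(\log n)$. We do not determine the constant.

Several earlier results go beyond [8] for bounded degrees. Keevash and Staden [12] decomposed dense typical regular graphs into arbitrary lists of $2$-factors, and Kang, Methuku and Oviedo [10] found the asymptotic minimum degree threshold for such decompositions. Ehard and Joos [6] allowed arbitrary regular graphs of bounded degree, provided that linearly many of them have linearly many vertices in components of bounded size. Approximate decompositions were obtained by Kim, Kühn, Osthus and Tyomkyn [13] for bounded degree, and by Allen, Böttcher, Hladký and Piguet [1] for bounded degeneracy.

As in [8], we combine an approximate decomposition with an absorber. We use the following ideas from elsewhere.

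- Embedding one cluster at a time by hypergraph matchings comes from [6], and finishing with an independent set from [1].
- Controlling a matching by test functions goes back to [2, 5]. The reweighting in Lemma 3.6 resembles Johansson's colouring procedure (see [18]).
- The way we schedule the use of edges is inspired by spatial coupling in coding theory and hashing [14, 20].
- Covering a leftover with reserved edges is standard in design theory [11]. Lemma 4.5 is an analogue of the omni-absorbers of Delcourt and Postle [4], and uses Beneš routing [3].

Section 2 outlines the argument, Section 3 collects the tools, and Section 4 proves both results. Section 5 discusses the constant.

## 2. Proof sketch

We call the $F_i$ *guests*. Suppose that we embed their vertices one at a time, and that the unused edges resemble a random graph of density $\rho$. A vertex with $\Delta$ embedded neighbours then has about $\rho^\Delta n$ possible images. For $\Delta=c\log n$, this process gets stuck at the constant density $e^{-1/c}$. However, our absorber can only handle a leftover of density $(\log n)^{-C}$.

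We therefore exhaust different edges at different times. We split the host into clusters and fill them in turn. For each host vertex $w$ and each later cluster, we fix in advance a time window in which the edges from $w$ to that cluster will be used. A guest vertex may be mapped to $w$ only if these windows suit its later neighbours. This leaves it a proportion $e^{-O(\Delta)}$ of its possible images. The windows overlap, so when a vertex is embedded, most of the edges it needs come from windows that are far from closing. This costs only another factor $e^{-O(\Delta)}$, even at the end of the process.

For the absorber, we embed a few guests apart from some far-apart vertices. These can later be permuted among the remaining positions. We use this freedom in two ways. First, we cover an unknown leftover at the expense of some edges of a sparse reserve $X$. Second, we cover whatever remains of $X$. For the second step, we use a hypercube to split the condition that a subgraph of $X$ has prescribed degrees into conditions of polylogarithmic size. Each of these is handled by an explicit gadget.

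## 3. Preliminaries

### 3.1. Notation

Throughout, $V$ is a set of $n$ vertices, $B$ is a sufficiently large absolute constant, and $n$ is large in terms of $B$. We put
$$L=\log n,\qquad \Delta=\lfloor L/2000\rfloor,\qquad \varepsilon=L^{-B},\qquad \beta=\varepsilon^7 .$$
We fix $\eta=(1+o(1))\varepsilon^8$ such that $\eta n$ is an even integer. The notation $\tilde O(\cdot)$ hides a factor $L^C$, where $C$ is an absolute constant *independent of $B$*. We write $a=b\pm c$ if $|a-b|\le c$.

We identify graphs with the indicator vectors of their edge sets, so sums of graphs are multigraphs. The *codegree* of a graph is the maximum number of common neighbours of two distinct vertices. For a vertex set $Z$, we let $N(Z)=\bigcup_{z\in Z}N(z)$ and $N[Z]=Z\cup N(Z)$. Graphs *pack* into $G$ if $G$ contains edge-disjoint copies of them.

### 3.2. Probabilistic tools

We use Chernoff's inequality and the following two bounds.

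**Lemma 3.1** (McDiarmid [16], Freedman [7]).

(i) *If $f$ is a function of independent variables, and changing the $i$th changes $f$ by at most $c_i$, then $\mathbb P[|f-\mathbb Ef|\ge a]\le2\exp(-2a^2/\sum_i c_i^2)$.*

(ii) *Suppose that a martingale has increments of absolute value at most $b$, and that its conditional variances sum to at most $\sigma^2$. Then it ever moves by $a$ from its initial value with probability at most $2\exp(-a^2/(2\sigma^2+2ab))$.*

We also need the local lemma, both for independent variables and for independent uniformly random bijections (see [15] and [9, Section 1.1]). An *assignment* specifies the value of one variable, or the image of one element under one bijection. It *involves* that variable, or that element and its image.

**Lemma 3.2.** *In either setting, suppose that each bad event is a conjunction of at most two assignments. Suppose also that the bad events involving any given variable or element have total probability at most $1/16$. Then with positive probability no bad event occurs.*

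*Proof.* Apply the lopsided local lemma with weights $2\mathbb P[A]$. The neighbours of any event have total weight at most $1/2$. ∎

We often consider *tasks* $x$, each with a probability distribution $\mu_x$ on sets of *resources*. The sets in the support of $\mu_x$ are the *options* of $x$. The *load* of a resource $z$ is $\sum_x\sum_{S\ni z}\mu_x(S)$. Lemma 3.2 immediately gives the following.

**Corollary 3.3.** *If all options have size at most $K$ and all loads are at most $1/(16K)$, then we can choose pairwise disjoint options, one for each task.*

### 3.3. Embedding results

A random map $\phi\colon Y\to V$ is *spread* if $\mathbb P[\phi(x_i)=v_i\text{ for all }i\le j]\le(2/n)^j$ for all $j\le n/4$, all distinct $x_1,\dots,x_j\in Y$ and all $v_1,\dots,v_j\in V$. The next lemma uses the switching argument of Sauer and Spencer [19].

**Lemma 3.4.** *Let $F$ be an $n$-vertex graph and $H$ a graph on $V$, with $\Delta(F)(\Delta(H)+1)\le n/20$. Let $P\subseteq V(F)$ with $|P|\le n/10$. Given a bijection $\phi\colon V(F)\to V$, call an edge of $F$ bad if it is not contained in $P$ and is mapped to an edge of $H$.*

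(i) *If there are $b$ bad edges, we can eliminate them all by changing $\phi$ on at most $2b$ vertices outside $P$.*

(ii) *Among the bijections without bad edges that agree with a given injection on $P$, a uniformly random one is spread on $V(F)\setminus P$.*

*Proof.* Let $x\notin P$. Call $y\notin P\cup N_F[x]$ a *partner* of $x$ if swapping their images leaves no bad edge at $x$ or $y$. At most $|P|+1+\Delta(F)+2\Delta(F)\Delta(H)\le n/4$ vertices are not partners. This gives (i).

For (ii), condition on the images of $x_1,\dots,x_{j-1}$. A bijection with $\phi(x_j)=v_j$ gives at least $n/2$ others, by swapping $x_j$ with a partner outside $\{x_1,\dots,x_{j-1}\}$. Each bijection arises in this way at most once. ∎

**Lemma 3.5.** *Let $\Gamma$ be a graph with $V\subseteq V(\Gamma)$ and $\tilde O(\beta n^2)$ edges, and call the vertices in $V$ roots. Suppose that roots have degree $\tilde O(\beta n)$, that other vertices have degree at most $K=\tilde O(1)$, and that any two roots have $\tilde O(\beta^2n)$ common neighbours. Let $\phi\colon V(\Gamma)\to V$ be a random map which fixes the roots, is spread on the other vertices, and always sends edges injectively to edges of the complete graph on $V$. Then with positive probability $\phi(\Gamma)$ has codegree $\tilde O(\beta^2n)$.*

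*Proof.* Fix distinct $u,v\in V$. A *witness* consists of $w\in V\setminus\{u,v\}$ and edges $yz,y'z'$, together with the demand that $\phi(y)=u$, $\phi(y')=v$ and $\phi(z)=\phi(z')=w$. We only consider demands that are consistent and fix the roots. A witness with $j$ non-roots has weight $(2/n)^j$.

Weighted in the same way, the edges that can be mapped to $uw$ have total weight at most $\mathbf 1[uw\in\Gamma]+\tilde O(\beta)$. Summing over $w$, the witnesses whose two edges share no non-root have total weight $\tilde O(\beta^2n)$. In any other witness, $z=z'$ is a non-root. Those in which two, one or none of $y,y'$ are roots have total weight $\tilde O(\beta^2n)$, $\tilde O(\beta)$ and $\tilde O(\beta)$, respectively. So the total weight is at most some integer $\Lambda=\tilde O(\beta^2n)$, and we may assume that $\Lambda\ge\beta^2n$.

Suppose that $u,v$ have at least $6\Lambda(4K+1)$ common neighbours in $\phi(\Gamma)$, and pick a satisfied witness for each. Every non-root occurs in at most $K$ of these witnesses. Hence $6\Lambda$ of them have pairwise disjoint sets of non-roots. This has probability at most $\Lambda^{6\Lambda}/(6\Lambda)!\le2^{-6\Lambda}$. A union bound over $u,v$ finishes the proof. ∎

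### 3.4. A weighted greedy process

The next lemma allows loads close to $1$ and options of logarithmic size. It suffices that each option has a reasonable chance of being available *at the time of its task*.

Consider tasks $1,\dots,N$. Write $\mu_x[z]=\sum_{S\ni z}\mu_x(S)$ and $\mu_x[z,z']=\sum_{S\ni z,z'}\mu_x(S)$, and let $\ell_x(z)=\sum_{y\le x}\mu_y[z]$. A *test* is a function $g(x,S)$ with values in $[0,1]$. Its *mean* is $E_g=\sum_{x,S}\mu_x(S)g(x,S)$.

**Lemma 3.6.** *Let $\kappa=n^{-1/100}$ and $\theta=n^{-1/2}$. Suppose that there are at most $n^3$ tasks and at most $n^3$ resources, and that all options have size at most $L$. Assume the following.*

(a) *$\ell_N(z)\le1-\kappa$ for all $z$, and $\prod_{z\in S}(1-\ell_{x-1}(z))\ge\kappa$ for every option $S$ of every task $x$.*

(b) *$\mu_x[z]\le\theta$ and $\sum_y\mu_y[z,z']\le\theta$ for all $x$ and all $z\ne z'$.*

*Then, given at most $n^{10}$ tests, there are pairwise disjoint options $S_1,\dots,S_N$ such that each of these tests $g$ satisfies*
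$$\sum_xg(x,S_x)=E_g\pm n^{-1/6}(E_g+\sqrt n).$$

In particular, for a set $\Omega$ of resources, the test $|S\cap\Omega|/L$ ensures that the number of unused resources in $\Omega$ is
$$\sum_{z\in\Omega}(1-\ell_N(z))\pm n^{-1/6}(|\Omega|+L\sqrt n).\tag{3.1}$$

*Proof.* Let $\delta=n^{-1/5}$. We define numbers $q_x(z)$, starting with $q_0(z)=1$. Let $w_x(A)=\prod_{z\in A}q_x(z)^{-1}$ if $A$ avoids $S_1\cup\dots\cup S_x$, and let $w_x(A)=0$ otherwise. In step $x$, put $Z_x=\sum_S\mu_x(S)w_{x-1}(S)$ and choose $S_x=S$ with probability $\mu_x(S)w_{x-1}(S)/Z_x$. For every resource $z$, used or not, set
$$q_x(z)=q_{x-1}(z)-\frac1{Z_x}\sum_{S\ni z}\mu_x(S)w_{x-1}(S\setminus\{z\}).\tag{3.2}$$
We stop before step $x$ unless $Z_x=1\pm\delta$ and $q_{x-1}(z)=1-\ell_{x-1}(z)\pm3\delta$ for all $z$.

Suppose that step $x$ is carried out. By (a), $w_{x-1}\le2/\kappa$ on all subsets of options of tasks $y\ge x$. Thus (3.2) subtracts at most $3\theta/\kappa$, and so $q_x(z)=1-\ell_x(z)\pm5\delta$. It follows that $w_x\le2/\kappa$ on all subsets of options of tasks $y>x$.

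Let $p_x(z)$ and $p_x(z,z')$ be the conditional probabilities that $S_x$ contains $z$, and both $z$ and $z'$. They are at most $3\mu_x[z]/\kappa$ and $3\mu_x[z,z']/\kappa$. If $z$ is unused before step $x$, then (3.2) reads $q_x(z)=q_{x-1}(z)(1-p_x(z))$. Hence
$$w_x(A)=w_{x-1}(A)\,\frac{\mathbf 1[A\cap S_x=\emptyset]}{\prod_{z\in A}(1-p_x(z))}.\tag{3.3}$$

*Claim. Let $\Phi(x)=\sum_j\omega_jw_{\min(x,t_j)}(A_j)$, where $A_j$ is contained in an option of task $t_j+1$. Suppose that $\omega_j\ge0$, that $\sum_j\omega_j\le1$, and that $\sum_{j:z\in A_j}\omega_j\le\theta$ for all $z$. Then with probability at least $1-\exp(-n^{1/20})$ we have $\Phi(x)=\Phi(0)\pm\delta$ after every step that is carried out.*

*Proof of claim.* By the Bonferroni inequalities, the conditional expectation of the numerator in (3.3) differs from the denominator by at most
$$\sum_{\{z,z'\}\subseteq A}\big(p_x(z,z')+p_x(z)p_x(z')\big).$$
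By (b), these quantities sum to $O(L^2\theta/\kappa^2)$ over all steps. So the total drift of $\Phi$ is $O(L^2\theta/\kappa^3)=o(\delta)$.

For $x\le t_j$, we also have
$$|w_x(A_j)-w_{x-1}(A_j)|\le\frac2\kappa\sum_{z\in A_j}\big(\mathbf 1[z\in S_x]+2p_x(z)\big).$$
Thus each step changes $\Phi$ by at most $6L\theta/\kappa$, and the conditional expectations of the absolute changes sum to at most $18L/\kappa^2$. The conditional variances therefore sum to $O(L^2\theta/\kappa^3)$. As $\delta^2\kappa^3/\theta=n^{0.07}$, the claim follows from Lemma 3.1(ii). ∎

Apply the claim to every $Z_x$, and to every sum $\sum_{y\le x}\sum_{S\ni z}\mu_y(S)w_{y-1}(S\setminus\{z\})$. The hypotheses hold by (b), and the initial values are $1$ and $\ell_x(z)$. By (3.2), with high probability the process never stops early.

Finally, for each test $g$, apply the claim to
$$(E_g+\sqrt n)^{-1}\sum_{x,S}g(x,S)\mu_x(S)w_{x-1}(S).$$
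This is possible since all loads are at most $1$. It shows that the conditional expectations of the $g(x,S_x)$ sum to $E_g\pm3\delta(E_g+\sqrt n)$. Apply Lemma 3.1(ii), stopping if this sum exceeds $2(E_g+\sqrt n)$. The further deviation is at most $\delta(E_g+\sqrt n)$, except with probability $\exp(-\Omega(n^{1/10}))$. ∎

## 4. Main proof

### 4.1. The approximate decomposition

**Lemma 4.1.** *Let $G$ be a regular graph on $V$ whose complement $H$ has degree at most $\varepsilon^6n$ and codegree at most $\varepsilon^{12}n$. Let $F_1,\dots,F_t$ be regular $n$-vertex graphs whose degrees lie in $[1,\Delta]$ and sum to $\deg(G)-\eta n$. Let $\mathcal E$ be a family of at most $n^3$ star forests on $V$, each with at most $\sqrt n$ edges. Then $F_1,\dots,F_t$ pack into $G$ so that each member of $\mathcal E$ contains at most $5\eta\sqrt n$ uncovered edges of $G$.*

*Proof.* We regard the guests as vertex-disjoint, and note that $t\le n$. Put
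$$p=\deg(G)/n,\qquad k=\lceil\varepsilon^{-9}\rceil,\qquad\zeta=\varepsilon^{10},\qquad\xi=\varepsilon^{11}.$$
Let $h(S,v)=p^{-|S|}$ if $v$ is adjacent in $G$ to all of $S$, and let $h(S,v)=0$ otherwise. For $|S|\le L$ we have $h(S,v)\le2$. The Bonferroni inequalities, applied to the closed $H$-neighbourhoods of the vertices in $S$, give $\sum_vh(S,v)=(1\pm\xi)n$.

**Step 1: partitioning the host.** Let $m=(1+o(1))n^{1/10}$ be a multiple of $2k$, and let $q=n/m$. Split $[m]$ into $2k$ *blocks* of equal size, and match the blocks in pairs $I,I'$. Call $a,b\in[m]$ a *generic* pair if they do not lie in a common set $I\cup I'$.

Assign the vertices of $V$ independently and uniformly to *clusters* $V_1,\dots,V_m$, and let $V_I=\bigcup_{a\in I}V_a$. By Chernoff's inequality and Lemma 3.1(i), we can fix an outcome with the following properties. (For (H3), first expose the centres of the stars.)

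- **(H1)** $|V_a|=q\pm L\sqrt n$ and $|V_I|=n/2k\pm L\sqrt n$.
- **(H2)** $\sum_{v\in V_a}h(S,v)=(1\pm2\xi)q$ whenever $|S|\le L$.
- **(H3)** In each $E\in\mathcal E$, at most $\eta\sqrt n$ edges do not join a generic pair of clusters, and each vertex has at most $2\sqrt n/m$ neighbours in each cluster.

In particular, $|N_H(w)\cap V_a|\le2\varepsilon^6q$ for all $w$ and $a$.

**Step 2: partitioning the guests.** Let $f=\lfloor\zeta n/2k\rfloor$. In each $F_i$, greedily choose a set $Z_i$ of $2kf$ vertices at pairwise distance at least $6$. These vertices will be embedded last. We claim that there are partitions of $Z_i$ into sets $Z_{i,I}$ of size $f$, one for each block, and of $V(F_i)\setminus Z_i$ into sets $X_{i,1},\dots,X_{i,m}$, with the following properties. We write $X_a=\bigcup_iX_{i,a}$.

- **(G1)** $f+\sum_{a\in I}|X_{i,a}|=|V_I|$ and $N(Z_{i,I})\subseteq\bigcup_{a\in I'}X_{i,a}$.
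- **(G2)** If distinct $y\in X_{i,a}$ and $x\in X_{i,b}$ have distance at most $3$, then $a\neq b$. Moreover, $a,b$ is generic unless $x,y\in N(z)$ for some $z\in Z_i$.
- **(G3)** $|X_{i,a}|=(1-\zeta)q\pm n^{2/3}$ and $|X_{i,a}\cap N(Z_i)|\le2\Delta\zeta q$.
- **(G4)** For $j\in\{2,3\}$, at most $n^{1.01}/m^j$ paths on $j$ vertices in $F_i$ run through any given sequence of $j$ sets $X_{i,a}$.
- **(G5)** For $a\ne b$, the number $e_{ab}$ of edges between $X_a$ and $X_b$ is $(p-\eta\pm o(\eta))q^2$ if $a,b$ is generic, and $o(q^2)$ otherwise.

To see this, split $Z_i$ arbitrarily, and take a bijection $V(F_i)\to V$ which sends $Z_{i,I}$ into $V_I$ and $N(Z_{i,I})$ into $V_{I'}$. Apply Lemma 3.4(i) to the third power of $F_i$, with $P=N[Z_i]$, forbidding all edges inside the sets $V_I\cup V_{I'}$. Record only the block of each image.

Next, relabel the blocks by a uniformly random permutation that preserves their pairing. By (H1), we can restore the correct block sizes by moving $O(kL\sqrt n)$ vertices outside $P$. Another application of Lemma 3.4(i) removes the resulting bad edges. Altogether this repair changes the blocks of at most $n^{0.51}$ vertices.

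Finally, give each vertex outside $P$ a uniformly random index in its block, and map each set $N(z)$ with $z\in Z_i$ to its block by a uniformly random injection. All these choices are independent, as are the choices for different guests.

Now (G1) and (G2) hold by construction. Any $j\le3$ vertices receive given indices with probability at most $(4k/m)^j$. So (G3) and (G4) hold with high probability by Lemma 3.1(i), applied with the blocks fixed and with deviation $n^{0.6}$.

For (G5), note that $O(\Delta\zeta n^2)=o(\eta n^2)$ guest edges lie inside the sets $N[z]$. Ignoring the repair, every other edge joins a given generic pair with probability $2/(m^2(1-1/k))$. The repair affects at most $n^{1.52}$ edges in total. An edge inside some $N(z)$ joins a given pair with probability $O(k/m^2)$, and $k\Delta\zeta=o(1)$. This gives the required expectations. Each guest contributes at most $n$ to $e_{ab}$, so Lemma 3.1(i) gives (G5).

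For $x\in X_b$, let $N^-(x)$ and $N^+(x)$ be the sets of its neighbours in $\bigcup_{a<b}X_a$ and $\bigcup_{a>b}X_a$, respectively.

**Step 3: times and types.** Independently, give each $x\in\bigcup_bX_b$ an exponentially distributed *time* $s(x)$ with mean $1$, and choose a uniform $u(x,y)\in(0,1)$ for each $y\in N^-(x)$. Call $x$ *faulty* if $\sum_{y\in N^-(x)}\log(1/u(x,y))>4\Delta$, or if $\sum_{x'\in N^+(y)}s(x')>4\Delta$ for some $y\in N^-(x)$. A sum of at most $\Delta$ independent exponential variables of mean $1$ exceeds $4\Delta$ with probability at most $2^\Delta e^{-2\Delta}$. So $x$ is faulty with probability at most $Le^{-\Delta}$.

For each faulty $x$, reset $s(x)$ to $0$ and all $u(x,y)$ to $1/2$. Now all $x$ and $y$ satisfy
$$\sum_{x'\in N^+(y)}s(x')\le4\Delta,\qquad\prod_{y'\in N^-(x)}u(x,y')\ge e^{-4\Delta}.\tag{4.1}$$

Let $j^*=\lceil\log(12/\eta)\rceil$. The *type* of an edge $xy$ with $y\in N^-(x)$ is
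$$\tau(x,y)=\min\{j^*,\lfloor s(x)+u(x,y)\rfloor\}.$$
Let $\pi_j(s)$ be the probability that, before resetting, an edge $xy$ has type $j$ and $s(x)\le s$. Put $\pi_j=\pi_j(\infty)$. We can fix an outcome with the following property.

- **(T)** For all $a<b$, all $j$ and all $s\in[0,\infty]$, there are $\pi_j(s)e_{ab}\pm\varepsilon^{20}q^2$ edges $xy$ of type $j$ with $x\in X_b$, $y\in X_a$ and $s(x)\le s$.

Indeed, apply Lemma 3.1(i) over the guests for $s=\infty$ and for all multiples $s\le L$ of $1/n$, and then use monotonicity in $s$.

Clearly $\pi_j\le e^{1-j}$. Suppose that $j<j^*$, $0<u\le1$ and $s\le j+1-u$. Considering the times in $(j+1-u,j+1)$, we see that $\pi_j-\pi_j(s)\ge e^{-j-1}u^2/2$. Hence
$$\pi_j\ge e^{-j-1}/2\qquad\text{and}\qquad1-\pi_j(s)/\pi_j\ge u^2/15.\tag{4.2}$$
Define a probability distribution by $\lambda_j=(1-\eta/2)\pi_j$ for $j<j^*$ and $\lambda_{j^*}=(1-\eta/2)\pi_{j^*}+\eta/2$. Then $\lambda_j\ge e^{-j}/6\ge\eta/200$ for all $j$, and $2\pi_{j^*}\le\lambda_{j^*}\le\eta$.

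**Step 4: scheduling the host edges.** For all $a<b$ and $w\in V_a$, choose $T(w,b)$ independently with distribution $\lambda$. We call $T(w,b)$ the *type* of the host edges from $w$ to $V_b$. For $y\in X_a$ and $w\in V_a$, let
$$\nu(y,w)=\frac1q\prod_{x\in N^+(y)}\frac{\mathbf 1[T(w,b(x))=\tau(x,y)]}{\lambda_{\tau(x,y)}},$$
where $x\in X_{b(x)}$. By (G2), the factors are independent and have mean $1$. By (4.1), $\nu(y,w)\le6^\Delta e^{5\Delta}/q\le n^{0.0035}/q$. We claim that the following hold with high probability.

- **(A1)** $\sum_{w\in V_a}\nu(y,w)h(S,w)=1\pm3\xi$ for all $y\in X_a$ and $|S|\le L$.
- **(A2)** $\sum_{y\in Y}\nu(y,w)=|Y|/q\pm n^{-0.01}$ for all $w\in V_a$, where $Y$ is $X_{i,a}$ or $X_{i,a}\cap N(Z_i)$.
- **(A3)** Let $a<b$, $w\in V_a$, $v\in V_b$, $j=T(w,b)$ and $s\in[0,\infty]$. Summing over the edges $xy$ with $x\in X_b$, $y\in X_a$ and $s(x)\le s$, we have
$$\sum\nu(x,v)\nu(y,w)=\frac{e_{ab}\,\pi_j(s)}{q^2\lambda_j}\pm o(\eta).$$
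- **(A4)** Each $E\in\mathcal E$ has at most $2\eta\sqrt n$ edges of type $j^*$.

Each of these follows from Lemma 3.1(i) and a union bound. In (A1), the summands are independent, and the expectation is given by (H2). In (A3), we condition on $T(w,b)$, the expectation is given by (T), and at most $n^2$ values of $s$ matter. By (G4), each of the at most $2m$ relevant variables changes the sum in (A2) or (A3) by at most $n^{0.02}/m$. So a deviation of $n^{-0.01}$ has probability $\exp(-\Omega(n^{0.04}))$. In (A4), the squared effects of the variables sum to at most $2n/m$ by (H3). Fix such an outcome.

**Step 5: embedding the clusters.** In stage $b=1,\dots,m$, we embed $X_b$ into $V_b$ using Lemma 3.6. Write $\phi$ for the map constructed so far. The tasks are the vertices of $X_b$, in non-decreasing order of time. The resources are the pairs $(i,v)$ with $v\in V_b$, and the edges of $G$ from $V_b$ to earlier clusters.

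For $x\in X_{i,b}$, the option $x\mapsto v$ consists of $(i,v)$ and the edges from $v$ to $\phi(N^-(x))$. Its probability is
$$\mu_x(v)=\nu(x,v)\,h(\phi(N^-(x)),v)/\Sigma_x,$$
where the normalising factor satisfies $\Sigma_x=1\pm3\xi$ by (A1). Thus $\mu_x(v)\le3\nu(x,v)\le n^{-0.89}$. Disjoint options extend the partial packing.

We first describe the tests used in each stage $c$ to prepare for every stage $b>c$.

*Tests for the loads.* A *target* is a family of partial maps, called *terms*, of one of the following two kinds.

- For a guest $F_i$ and $v\in V_b$, the terms are $x\mapsto v$ with $x\in X_{i,b}$.
- For an edge $vw$ of $G$ and a time $s$ as in (A3), the terms are $(x,y)\mapsto(v,w)$ for the edges $xy$ counted there.

Let $0\le c<b$. The weight $\omega_c(\psi)$ of a term $\psi$ is a product with one factor for each vertex $x$ in its domain. If $x$ is embedded in the first $c$ stages, the factor is $\mathbf 1[\phi(x)=\psi(x)]$. Otherwise it is $\nu(x,\psi(x))h(S,\psi(x))$, where $S$ is the set of images of the neighbours of $x$ embedded in those stages.

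By (G2), at most one vertex $y'\in X_c$ lies in or is adjacent to the domain of $\psi$, and each $y'$ does so for at most one term of a given target. If there is no such $y'$, then $\omega_c(\psi)=\omega_{c-1}(\psi)$. Otherwise $\omega_c(\psi)$ is a function of $\phi(y')$. Its mean under $\mu_{y'}$ is $\gamma_c(\psi)\omega_{c-1}(\psi)$, where $\gamma_c(\psi)$ is as follows.

- If $y'$ is not in the domain, then $\gamma_c(\psi)=\sum_u\mu_{y'}(u)h(S',u)$. Here $S'$ is the set of $\psi$-images of the unembedded neighbours of $y'$ in the domain. The set $S'$ lies in clusters after $V_c$, so it avoids $\phi(N^-(y'))$. Hence (A1) gives $\gamma_c(\psi)=1\pm7\xi$.
- If $y'$ is in the domain, then $y'=y$ in a term of the second kind, and $\gamma_c(\psi)=1/(p\Sigma_y)$.

Put $\gamma_c(\psi)=1$ if there is no such $y'$. Then $\gamma_c(\psi)$ is known before stage $c$, and it differs from $1$ for at most $2\Delta$ values of $c$.

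Let $\bar\omega_c=\omega_c/(\gamma_1\cdots\gamma_c)$, and note that $\sqrt n\,\bar\omega_c\le1$. For each target, we use the test that assigns to $y'\mapsto u$ the resulting value of $\sqrt n\,\bar\omega_c(\psi)$, where $\psi$ is the term associated with $y'$ (and $0$ if there is none). By (A2) and (A3), initially $\sum_\psi\bar\omega_0(\psi)\le2$. So each stage changes $\sum_\psi\bar\omega_c(\psi)$ by at most $4n^{-1/6}$, and all stages together change it by at most $n^{-1/20}$.

In stage $b$, the load of $(i,v)$ is $\sum_\psi\omega_{b-1}(\psi)/\Sigma_x$, summed over the corresponding target. The same formula gives the load $\ell^s(vw)$ placed on $vw$ by the tasks with time at most $s$. Since $\Delta\xi=o(\zeta)$, it follows from (G3), (A2) and (A3) that
$$\text{load of }(i,v)=1-\zeta\pm o(\zeta),\qquad\ell^s(vw)=\frac{e_{ab}}{pq^2}\cdot\frac{\pi_j(s)}{\lambda_j}\pm o(\eta),\tag{4.3}$$
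where $j$ is the type of $vw$.

*Tests for the pairs.* Let $w'\in V_c$, and let $w$ lie in an earlier cluster. We count the $x\in X_b$ with $w,w'\in\phi(N^-(x))$. By (G2), in each guest at most one task of stage $c$ can create such an $x$, by being mapped to $w'$. So the count is a test with mean at most $n^{0.11}$, and its value is at most $2n^{1/3}$.

*The hypotheses of Lemma 3.6.* Consider stage $b$. By the last estimate and (G2), any two resources occur together in at most $2n^{1/3}$ options. Since $\mu_x(v)\le n^{-0.89}$, condition (b) holds.

For (a), consider an edge resource $vw$ of type $j$, with $w\in V_a$. If $j=j^*$ or $a,b$ is not generic, its load is at most $2/3$ by (4.3) and (G5). Otherwise,
$$\ell^s(vw)=(1-\eta/2)\,\pi_j(s)/\pi_j\pm o(\eta),\tag{4.4}$$
so its total load lies in $[1-\eta,1-\eta/3]$.

Now suppose that $vw$ belongs to an option of $x$, with $w=\phi(y)$. Since $\nu(y,w)>0$, we have $j=\tau(x,y)$. If $j<j^*$, this implies $s(x)<j+1-u(x,y)$. By (4.2) and (4.4), in every case
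$$1-\ell^{s(x)}(vw)\ge u(x,y)^2/16.$$
By (4.1), the product in (a) is therefore at least $(\zeta/2)16^{-\Delta}e^{-8\Delta}\ge n^{-1/100}$. So Lemma 3.6 applies in every stage.

*Further tests.* Let $U_{i,I}$ be the set of vertices of $V_I$ not used by $F_i$ after stage $m$. By (G1), $|U_{i,I}|=f$. We can also ensure the following.

- **(F1)** For $v\in V_I$ and $w\in V_{I'}$, there are $O(\Delta\varepsilon f)$ indices $i$ with $v\in U_{i,I}$ and $w\in\phi(N(Z_i))$.
- **(F2)** $|U_{i,I}\cap N_H(w)|=O(\varepsilon^6f)$ and $|\phi(N(Z_{i,I}))\cap N_H(w)|=O(\Delta\varepsilon^6f)$ for all $i,I,w$.
- **(F3)** Each $E\in\mathcal E$ contains at most $5\eta\sqrt n$ uncovered edges of $G$.

For (F1), let $\mathcal I$ be a set of guests. If $\mathcal I$ is known before the stage of $v$, then (3.1) and (4.3) ensure that at most $2\zeta|\mathcal I|+n^{0.9}$ of them leave $v$ unused. If $\mathcal I$ is known before the stage of $w$, then by (A2) and (G3) a test ensures that at most $7\Delta\zeta|\mathcal I|+n^{0.9}$ of them have $w\in\phi(N(Z_i))$. Apply the earlier of these two bounds to all guests, and the later one to the guests counted by the earlier one. This leaves $O(\Delta\zeta^2n)=O(\Delta\varepsilon f)$ guests.

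The first part of (F2) follows by applying (3.1) to $\{(i,v):v\in V_a\cap N_H(w)\}$ for each $a\in I$. For the second part, (A1) shows that $\mu_y(N_H(w))\le1-p+O(\xi)\le2\varepsilon^6$ for every task $y$. Now use (G3) and one test in each stage.

For (F3), consider the edges of $E\cap G$ that join generic pairs and have type less than $j^*$. Each has load at least $1-\eta$. By (3.1), at most $\eta\sqrt n+2mLn^{1/3}\le2\eta\sqrt n$ of them remain uncovered. All other edges are accounted for by (H3) and (A4).

In total, each stage uses fewer than $n^{10}$ tests.

**Step 6: embedding the sets $Z_i$.** By (G1) and (G2), no edge between $V_I$ and $V_{I'}$ has been used. Choose independent uniformly random bijections $Z_{i,I}\to U_{i,I}$. An assignment $z\mapsto v$ creates the edges from $v$ to $\phi(N(z))\subseteq V_{I'}$. It is a bad event if an assignment creates an edge of $H$, or if two assignments for different guests create the same edge.

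By (F2), the events of the first kind involving a given element have total probability $O(\Delta\varepsilon^6)$. By (F1), any given edge is created by $O(\Delta\varepsilon f)$ assignments. So each element is involved in $O(\Delta^2\varepsilon f^2)$ events of the second kind, each of probability $f^{-2}$. Lemma 3.2 completes the packing, and (F3) remains true. ∎

### 4.2. Switchers

In Sections 4.2–4.5, we fix an integer $r\in[1,\Delta]$.

A *bundle* consists of some disjoint $r$-sets, called *sockets*, and equally many further vertices, called *heads*. A *filling* is a bijection from the sockets to the heads. It *covers* the edges from each socket to its head. Later, the sockets will be the neighbourhoods of the unembedded vertices of a guest, and the heads will be the host vertices that this guest has not used.

A family $\mathcal B$ of bundles *realises* a multigraph $M$ if, for some choice of one filling per bundle, the covered edges sum to $M$. All multigraphs realised by $\mathcal B$ have the same degrees. Vertex-disjoint bundles can be *merged* into one without losing any realised multigraph. Let $K(\mathcal B)$ be the sum of the complete graphs on all sockets. We will reserve these edges, because neighbourhoods in a guest need not be independent.

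Let $\mathcal M$ be a family of subgraphs of a graph $J$. A *switcher* for $\mathcal M$ is a pair $(\mathcal B,R)$ such that:

- $\mathcal B$ realises $R+M$ for every $M\in\mathcal M$;
- $\Gamma=R+K(\mathcal B)$ is a simple graph in which $V(J)$ is independent.

We call $\Gamma$ the *graph* of the switcher, and its vertices outside $V(J)$ *new*. Whenever we combine switchers, their new vertices are taken to be distinct. Their graphs are then edge-disjoint.

**Lemma 4.2.** *Let $u_1,\dots,u_K$ be distinct vertices. Let $a_1,\dots,a_K$ be other vertices, not necessarily distinct. The graphs $\sum_ja_ju_{\pi(j)}$, for $\pi\in S_K$, have a switcher with $O(r(K+r))$ new vertices.*

We call this switcher a *crossbar* with heads $u_j$ and *tails* $a_j$.

*Proof.* Take a prime $p$ with $\max(K,r)<p\le2\max(K,r)$. For $j\in[K]$ and $b\in\mathbb Z_p$, let
$$A_{j,b}=\{(i,b+ij):i\in[r]\}\subseteq[r]\times\mathbb Z_p.$$
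Any two of these sets share at most one point. For fixed $b$ they are disjoint, and for fixed $j$ they partition $[r]\times\mathbb Z_p$. For each $j$, replace the point $(1,0)$ of $A_{j,-j}$ by $a_j$. Any two sets still share at most one vertex, and they are still disjoint for fixed $b$.

Let bundle $b$ have sockets $A_{1,b},\dots,A_{K,b}$ and heads $u_1,\dots,u_K$. Let $R$ join all heads to all points other than $(1,0)$. Giving every $A_{j,b}$ the head $u_{\pi(j)}$ covers exactly $R+\sum_ja_ju_{\pi(j)}$. ∎

**Lemma 4.3.** *Let $J$ be a graph on $\tilde O(1)$ vertices, and let $V_0$ be an independent set in $J$. Let $\mathcal M$ be a family of subgraphs of $J$ which all have the same degree at each vertex. Then $\mathcal M$ has a switcher with $\tilde O(1)$ vertices, in whose graph no vertex has two neighbours in $V_0$.*

*Proof.* Suppose that $v$ has degree $g$ in the members of $\mathcal M$, and let $N=N_J(v)$. To *split* $v$, replace it in $J$ by $g$ new vertices $v_1,\dots,v_g$, each joined to $N$. Replace each $M\in\mathcal M$ by a graph $M'$ in which the $g$ edges at $v$ are distributed among the $v_j$, one to each, in any way we like.

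A switcher for the graphs $M'$ gives one for $\mathcal M$, as follows. For each $j$, add a crossbar with heads $N$, whose tails are $v$ and $|N|-1$ copies of $v_j$. If $v_ju\in M'$, let this crossbar cover $vu$ and the edges from $v_j$ to $N\setminus\{u\}$, besides its fixed edges. Together with $M'$, we obtain $M$ and all edges between $\{v_1,\dots,v_g\}$ and $N$. We add the latter edges to $R$.

First split all vertices of $V_0$. As $V_0$ is independent, no crossbar contains two of its vertices. Since these vertices do not appear again, this ensures the last assertion.

Next, add a new vertex joined to all vertices of odd degree. Its edges are added to the current graph, to every member of the family, and to $R$. Now every member has an orientation with equal in- and outdegrees. Split every vertex, declaring half of its copies to be tails and the other half heads. Give the outgoing edges to the tails and the incoming edges to the heads. Each member becomes a perfect matching between tails and heads, so one more crossbar completes the construction. We have used $\tilde O(1)$ crossbars, each of size $\tilde O(1)$. ∎

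### 4.3. Absorbing the reserve

We regard integer flows on a hypercube as vectors indexed by its edges, with a fixed orientation. A *square* is the unit flow around a $4$-cycle. Part (i) below is the routing theorem of Beneš [3].

**Lemma 4.4.** *The following hold in the $m$-dimensional hypercube.*

(i) *Given source–target pairs with distinct sources and distinct targets, there are walks of length at most $2m$ joining them, which together traverse each edge at most four times.*

(ii) *Every integer circulation with values in $[-8,8]$ is an integer combination of squares with coefficients in $[-16,16]$.*

*Proof.* We use induction on $m$, and consider the two facets given by the last coordinate.

(i) Deleting the last coordinate turns the pairs into a bipartite multigraph of maximum degree at most $2$. Colour its edges properly with the two facets. Each walk moves to its facet if necessary, is routed there by induction, and then moves to its target.

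(ii) Let $f_0,f_1$ be the restrictions to the facets. Then $f_0+f_1$ is a circulation on the $(m-1)$-cube. Its odd-valued edges form an even graph, and so they support a circulation $o$ with values $\pm1$. The circulations $g_0=(f_0+f_1+o)/2$ and $g_1=(f_0+f_1-o)/2$ are integral, with values in $[-8,8]$.

For each edge $e$ of the $(m-1)$-cube, subtract $(f_0-g_0)(e)$ times the square through the two copies of $e$. This leaves $g_0$ and $g_1$ on the facets. By flow conservation, it leaves nothing between them. Now apply induction to both facets. ∎

**Lemma 4.5.** *Let $X$ be a graph on $V$ with maximum degree at most $d$, where $1\le d\le n$, and let $M_0\subseteq X$. The subgraphs of $X$ with the same degrees as $M_0$ have a switcher with the following properties. It has $\tilde O(dn)$ new vertices, and each bundle has $\tilde O(1)$ vertices. In its graph, new vertices have degree $\tilde O(1)$, vertices of $V$ have degree $\tilde O(d)$, and any two vertices of $V$ have $\tilde O(1)$ common neighbours.*

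*Proof.* Take a hypercube $Q$ of dimension $O(L)$, partitioned into between $2n$ and $4n$ parallel subcubes of a common size in $[d,2d)$. Regard the vertices of $V$ as unit vectors in $\mathbb Z^V$. Label the subcubes with the vectors $\pm v$, using each label once or twice. Nodes inherit the label of their subcube. Fix subcubes $Q_v^+$ and $Q_v^-$ with labels $v$ and $-v$.

For each ordered pair $(u,v)$ with $uv\in X$, choose a source in $Q_u^+$ and a target in $Q_v^-$, so that all chosen nodes are distinct. Join them by Lemma 4.4(i), and let $P_{uv}$ be the unit flow along the resulting walk.

Call the edges of $Q$ and of $X$ *elements*. For an edge $e$ of $Q$, let $\partial e$ be the label of its initial node minus the label of its terminal node. For $e=uv\in X$, let $\partial e=u+v$. Extend $\partial$ linearly. The following integer combinations $\rho$ of elements satisfy $\partial\rho=0$, and we call them *relations*:

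- the squares of $Q$;
- the vectors $uv-P_{uv}$;
- the single edges of $Q$ that lie inside one of the subcubes.

We have $\sum_e|\rho(e)|=O(L)$ for each relation $\rho$, and $\sum_\rho|\rho(e)|=O(L)$ for each element $e$.

*Claim. If $M\subseteq X$ has the same degrees as $M_0$, then $M-M_0=\sum_\rho c_\rho\rho$ for some integers $c_\rho\in[-16,16]$.*

*Proof of claim.* Decompose $M\triangle M_0$ into closed trails that alternate between $M$ and $M_0$. Mark the positions on each trail alternately $+$ and $-$. For an edge with $u$ in the $+$ position and $v$ in the $-$ position, put $c_{uv}=(M-M_0)(uv)$. Let all other $c_{uv}$ be $0$. Then $\sum_vc_{uv}=\sum_vc_{vu}=0$ for every $u$, and
$$M-M_0=\sum c_{uv}(uv-P_{uv})+f,\qquad\text{where }f=\sum c_{uv}P_{uv}.$$
The flow $f$ has values in $[-4,4]$. Its excesses lie in $\{0,\pm1\}$ and sum to zero on each subcube. By Lemma 4.4(i), there is a flow $f'$ inside the subcubes, with values in $[-4,4]$, such that $f+f'$ is a circulation. Apply Lemma 4.4(ii) to $f+f'$, and express $-f'$ using relations of the third kind. ∎

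Each $\partial e$ has the form $\pm u\pm v$, possibly with $u=v$. For each relation $\rho$ and element $e$, take $32|\rho(e)|$ *ports*. A port is a $u$–$v$ path (a cycle if $u=v$) with new internal vertices. It has three edges if the two signs agree, and four otherwise. Colour its edges alternately $0$ and $1$, so that the degree vector of colour $1$ minus that of colour $0$ is $\operatorname{sgn}(\rho(e))\,\partial e$.

Let $J_\rho$ be the union of the ports belonging to $\rho$. Let $J_e$ be the union of the ports belonging to $e$, together with $e$ itself if $e\in X$. These graphs have $O(L)$ vertices, and each vertex of $V$ lies in $\tilde O(d)$ of them.

Given $M$, we distribute the edges of the ports as follows. On $(16+c_\rho)|\rho(e)|$ of the ports of $(\rho,e)$, give colour $1$ to $J_\rho$ and colour $0$ to $J_e$. On the remaining ones, do the opposite. Also give each $e\in M$ to $J_e$.

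Up to terms independent of $M$, the subgraph given to $J_\rho$ has degree vector $c_\rho\,\partial\rho=0$. Similarly, the subgraph given to $J_e$ has degree vector
$$(M-M_0)(e)\,\partial e-\sum_\rho c_\rho\,\rho(e)\,\partial e=0.$$
So these degrees do not depend on $M$, and Lemma 4.3 applies to each $J_\rho$ and $J_e$. We take $V_0=\emptyset$ for the graphs $J_e$ with $e\in X$. In all other cases, we let $V_0$ consist of the vertices in $V$.

Combine all these switchers, and add all ports to $R$. The result is the required switcher. Two vertices $u,v\in V$ can only have common neighbours in the switcher for $J_{uv}$, and the remaining bounds are immediate. ∎

### 4.4. Covering the leftover

**Lemma 4.6.** *There exist*

- *a graph $X$ on $V$ with maximum degree $O(\beta n)$ and codegree $O(\beta^2n)$,*
- *a family $\mathcal B$ of at most $\beta n$ bundles on $V$, each with at most $n/L^6$ vertices, and*
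- *a family $\mathcal E$ of at most $n^3$ star forests on $V$, each with at most $\sqrt n$ edges,*

*such that the following hold.*

(i) *$\mathcal B$ realises a graph $D$ for which $D+K(\mathcal B)$ is a subgraph of $X$.*

(ii) *If a graph $M$ on $V$ has at most $5\eta\sqrt n$ edges in each member of $\mathcal E$, then $\mathcal B$ realises $M+D'$ for some subgraph $D'$ of $X-K(\mathcal B)$.*

*Proof.* Take a prime $p\in[\sqrt n,2\sqrt n]$. Identify $V$ with a subset of $\mathbb F_p^2$ consisting of some full columns and part of one more. A *line* is the intersection of $V$ with a non-vertical line, so it has between $\sqrt n/2-1$ and $\sqrt n+1$ points. Let $g=\lfloor\sqrt n/L^5\rfloor$, and partition $V$ into $O(L^{10})$ classes, each contained in at most $g^2/p$ columns.

Number the vertices in binary. For each ordered pair of classes, possibly equal, and each binary digit, form a pair $(C,T)$. Here $C$ is the part of the first class with digit $0$, and $T$ is the part of the second class with digit $1$. This gives $O(L^{21})$ pairs of disjoint sets. Every edge on $V$ joins $C$ to $T$ for one of these pairs. Split each $T$ into $g$ *groups* $T_1,\dots,T_g$ of size at most $g$.

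Assign $s=\lfloor\beta\sqrt n/L^{27}\rfloor$ slopes to each pair $(C,T)$, using each slope at most once. This uses at most $\beta\sqrt n/L^5$ slopes. Call the lines with these slopes *active*. For an active line $\ell$ belonging to $(C,T)$, let $U=\ell\cap C$, so that $|U|\le g$. Split $\ell\setminus(C\cup T)$ into sets $U',W,W'$, each of size at least $\sqrt n/10$.

Let $X_1$ join any two points on a common active line. Form $X_2$ by including each other pair independently with probability $\beta$, and let $X=X_1+X_2$. The graph $X_1$ has degree at most $\beta n$ and codegree at most $\beta^2n$. A vertex outside $\ell$ has at most $\beta\sqrt n$ neighbours on $\ell$ in $X_1$. So by Chernoff's inequality, we may assume that $X$ has the required degree and codegree, and that the following hold in $X_2$.

- Each $w\notin\ell$ has at least $\beta\sqrt n/20$ neighbours in each of $U'$ and $W$.
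- Each vertex has at most $2\beta g$ neighbours in each group.
- Any two vertices have at most $2\beta^2g^2$ common neighbours in each $T$.

For each active line $\ell$ and each of its groups $T_j$, we construct a bundle with two kinds of sockets.

- For each $u\in U$, it has a socket $A'\subseteq W'$ with *default head* $u$.
- For each $w\in T_j\setminus\ell$, it has a socket $A\cup\{w\}$ with a default head $u'\in U'$. Here $A\subseteq W$, and $A\cup\{u'\}\subseteq N_{X_2}(w)$.

Each socket forms a clique of $X$ together with its default head. We want all these cliques to be edge-disjoint, and those in the same bundle to be vertex-disjoint.

We apply Corollary 3.3, with each socket and its default head chosen uniformly at random. The resources are the edges, and the pairs consisting of a bundle and a vertex of its set $U'\cup W\cup W'$. Each clique uses $O(L^2)$ resources. The properties of $X_2$ give the following bounds on the loads.

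- A bundle–vertex pair, or an edge between $U$ and $W'$, has load $O(rg/\sqrt n)$.
- An edge inside $W'$ or inside $U'\cup W$ has load $O(r^2g^2/n)$.
- An edge of $X_2$ can be used by at most one socket for each active line through either of its ends. So its load is $O\big((\beta\sqrt n/L^5)\cdot r/(\beta\sqrt n)\big)$.

All these are $O(L^{-4})$, so the cliques exist. Let $D$ be the graph covered by the default heads. This proves (i).

For (ii), consider an edge $uw$ with $u\in C$ and $w\in T$. At least $s-1$ active lines of $(C,T)$ contain $u$ and miss $w$. For each such line, one bundle contains both a socket $A'$ with default head $u$ and a socket $A\cup\{w\}$, with default head $u'$ say. Swapping these two heads covers $uw$, the edges from $u$ to $A$, and the edges from $u'$ to $A'$. We regard the swap as an option for $uw$. Its resources are the two sockets and the latter $2r-1$ edges. These edges run between $U$ and $W$ or between $U'$ and $W'$, so they lie in $X_1$ but in none of our cliques.

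Each resource belongs to a single line. Consider the edges $uw$ that have an option using it. If the resource is a socket, they form a star with at most $g$ edges. If it is an edge, then each bundle of the line contributes at most one edge $uw$, and different bundles contribute different vertices $w$. So in both cases they form a star forest with at most $g$ edges. Let $\mathcal E$ consist of these forests.

Given $M$ as in (ii), let each of its edges choose uniformly among its options for one suitable pair $(C,T)$. All loads are at most $5\eta\sqrt n/(s-1)=O(\varepsilon L^{27})$. By Corollary 3.3 there are disjoint options, and performing the corresponding swaps proves (ii).

It remains to reduce the number of bundles. For each slope, index the lines by $i\in\mathbb F_p$. The bundles for line $i$ and group $T_j$ with a given value of $i+j\bmod p$ are vertex-disjoint, and we merge them. This leaves at most $\beta n$ bundles, each with at most $2g^2(r+1)\le n/L^6$ vertices. ∎

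### 4.5. The absorber

**Lemma 4.7.** *Let $F_1,F_2,\dots$ be at least $n/L^2$ graphs, each $r$-regular on $n$ vertices. Then there exist $t_0\le n/L^2$, a graph $H$ on $V$, and a family $\mathcal E$ of at most $n^3$ star forests with at most $\sqrt n$ edges each, such that the following hold.*

(i) *$H$ is regular of degree $rt_0-\eta n\le\varepsilon^6n$, and has codegree at most $\varepsilon^{12}n$.*

(ii) *Let $M$ be an $\eta n$-regular graph on $V$ which is edge-disjoint from $H$ and has at most $5\eta\sqrt n$ edges in each member of $\mathcal E$. Then $H+M$ decomposes into $F_1,\dots,F_{t_0}$.*

*Proof.* Take $X,\mathcal B_1,\mathcal E,D$ from Lemma 4.6, and let $X^-=X-K(\mathcal B_1)$. By repeated use of Dirac's theorem, there is an $\eta n$-regular graph $Y$ on $V$ that is edge-disjoint from $X$. Apply Lemma 4.5 to $X^-+Y$, with $M_0=X^--D+Y$ and $d=O(\beta n)$. This gives a switcher $(\mathcal B_2,R)$ with graph $\Gamma$. Let $\mathcal B=\mathcal B_1\cup\mathcal B_2$. We claim that
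$$\mathcal B\text{ realises }X^-+R+M\tag{4.5}$$
for $M=Y$, and for every $\eta n$-regular $M$ with at most $5\eta\sqrt n$ edges in each member of $\mathcal E$.

For $M=Y$, let $\mathcal B_1$ realise $D$ and let $\mathcal B_2$ realise $R+M_0$. In the other case, $\mathcal B_1$ realises $M+D'$ for some $D'\subseteq X^-$. As $M+D'$ and $D$ have the same degrees, so do $X^--D'$ and $M_0$. Hence $\mathcal B_2$ realises $R+X^--D'$, which proves (4.5).

*Attaching the guests.* Let $K=\tilde O(1)$ bound both the size of the bundles in $\mathcal B_2$ and the degrees of the new vertices in $\Gamma$. Each bundle contributes to the degree of each of its vertices in $R+M_0$. So each new vertex lies in at most $K$ bundles, and each vertex of $V$ lies in $\tilde O(\beta n)$ bundles. We can therefore greedily merge $\mathcal B_2$ into $\tilde O(\beta n)$ bundles, each with at most $n/(KL^6)$ vertices. Now $\mathcal B$ consists of $t_0=\tilde O(\beta n)$ bundles.

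For each $i\le t_0$, greedily choose a set $Z_i\subseteq V(F_i)$ of vertices at pairwise distance at least $5$, one for each socket of the $i$th bundle. Identify their neighbourhoods with these sockets. Keep the vertices of $F_i$ outside $N[Z_i]$ distinct from all other vertices. Let
$$\Gamma^*=X\cup\Gamma\cup\bigcup_{i\le t_0}(F_i-Z_i),$$
where the guest edges inside a socket are identified with the corresponding edges of $K(\mathcal B)$. Then $X^-$, $R$ and the graphs $F_i-Z_i$ are edge-disjoint subgraphs of $\Gamma^*$.

The graph $\Gamma^*$ satisfies the hypotheses of Lemma 3.5. For the condition on common neighbours, note that a vertex of $F_i$ outside $N[Z_i]$ has neighbours in at most one socket, and that any two vertices lie in at most one common socket. So the guests add at most $r$ common neighbours to any two roots.

*Mapping into $V$.* We construct a random map $\phi\colon V(\Gamma^*)\to V$ which fixes $V$. Initially, the edges of $X$ count as used. First we map the $N=\tilde O(\beta n^2)$ new vertices of $\Gamma$ one at a time. The image of $x$ is chosen uniformly, avoiding:

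- the images of the vertices already mapped that share a bundle with $x$, are adjacent to $x$ in $\Gamma$, or have a common new neighbour with $x$ in $\Gamma$;
- the vertices joined by a used edge to the image of a neighbour of $x$;
- the vertices that have already received at least $10N/n$ new vertices.

The last rule keeps the maximum degree of the used edges at $\tilde O(\beta n)$. So there are always at least $n/2$ choices. The resulting map is injective on each bundle and on the edges of $X\cup\Gamma$.

Next we treat $F_1,\dots,F_{t_0}$ in turn. Temporarily map $Z_i$ onto the images of the heads of the $i$th bundle, and delete the edges at $Z_i$. Apply Lemma 3.4 with $P=N[Z_i]$, forbidding all edges used so far, to choose a uniformly random extension to a bijection $V(F_i)\to V$. This is possible because the used edges always have maximum degree $\tilde O(\beta n)$.

Conditioning step by step shows that $\phi$ is spread on $V(\Gamma^*)\setminus V$. By Lemma 3.5, we can fix $\phi$ so that $\phi(\Gamma^*)$ has codegree $\tilde O(\beta^2n)\le\varepsilon^{12}n$. Let
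$$H=\phi\Big(X^-+R+\sum_{i\le t_0}(F_i-Z_i)\Big).$$
Any filling of the $i$th bundle completes $\phi(F_i-Z_i)$ to a copy of $F_i$ on $V$. So whenever (4.5) holds, $H+M$ is a sum of copies of $F_1,\dots,F_{t_0}$. Taking $M=Y$ shows that $H$ is $(rt_0-\eta n)$-regular, which gives (i). In (ii), the graph $H+M$ is simple, so the copies are edge-disjoint. ∎

### 4.6. Proofs of Theorem 1.2 and Proposition 1.3

**Proof of Theorem 1.2.** We may discard guests of degree $0$. Then $t\ge(n-1)/\Delta$, so some degree $r$ occurs at least $(n-1)/\Delta^2\ge n/L^2$ times. Apply Lemma 4.7 to the guests of degree $r$, to obtain $t_0$, $H$ and $\mathcal E$. After relabelling, the guests it uses are $F_1,\dots,F_{t_0}$.

Let $G$ be the complement of $H$. The degrees of the remaining guests sum to $n-1-rt_0=\deg(G)-\eta n$. By Lemma 4.1, they pack into $G$ so that the graph $M$ of uncovered edges has at most $5\eta\sqrt n$ edges in each member of $\mathcal E$. Since all guests are regular and spanning, $M$ is $\eta n$-regular. By Lemma 4.7(ii), $H+M$ decomposes into $F_1,\dots,F_{t_0}$. ∎

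**Proof of Proposition 1.3.** Choose an even $r$ with $(2+\gamma/2)L\le r\le(2+\gamma)L$, and let $t=\lfloor(n-1)/r\rfloor$. McKay [17] showed that for $r=o(n^{1/3})$, the number of $r$-regular graphs on $V$ is
$$\frac{(rn)!}{(rn/2)!\,2^{rn/2}\,(r!)^n}\,e^{-O(r^2)}=\Big(\frac{en}r\Big)^{rn/2}e^{-O(n\log r)}.$$
So the number of $t$-tuples of such graphs is
$$\exp\Big(\frac{n^2}2\log\frac nr+\frac{n^2}2-o(n^2)\Big).$$
A tuple that packs into $K_n$ is determined by a colouring of the edges of $K_n$ with $t+1$ colours, together with $t$ permutations of $V$. The number of such tuples is therefore at most
$$(t+1)^{\binom n2}(n!)^t\le\exp\Big(\frac{n^2}2\log\frac nr+\frac{n^2L}r+o(n^2)\Big).$$
Since $L/r\le1/(2+\gamma/2)<1/2$, some tuple does not pack. Add to it a regular graph of degree $n-1-rt<r$, which exists because $n(n-1-rt)$ is even. ∎

## 5. Concluding remarks

We have shown that
$$\Big\lfloor\frac{\log n}{2000}\Big\rfloor\le\Delta^*(n)\le(2+o(1))\log n$$
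for large $n$. The count in Proposition 1.3 suggests that the upper bound is the truth.

**Conjecture 5.1.** $\Delta^*(n)=(2+o(1))\log n$.

We have not been able to prove this. The constant $1/2000$ comes from Lemma 4.1 and has not been optimised, but we do not expect optimisation to reach $2$. Heuristically, the count charges each vertex of an $r$-regular guest for $r/2$ edges, whereas the last vertices in a sequential embedding must fit all $r$ of their edges at once. The main missing ingredient appears to be an approximate decomposition for degrees up to $(2-o(1))\log n$.
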